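\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\widehat{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Class}{\mathcal{O}}
\newcommand{\MM}{\mathsf{M}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Sharp Fourier type and sharp Walsh type]
{Sharp Fourier type with respect to \\ the circle and the Cantor group}
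\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The sharp Fourier type and the sharp Walsh type of an arbitrary
Banach space are shown to coincide. In particular, Fourier type $p$
implies Walsh type $r$ for every $r<p$. Along the way, the twiddle
factors of the binary fast Fourier transform are found to have no
effect on the exponential growth of its vector-valued norms.
\end{abstract}

\maketitle

\section*{Introduction}

Let $1 \le p \le 2$ and let $p'$ be the conjugate exponent. A complex
Banach space $X$ has type $p$ with respect to a compact abelian group
$G$ when the Hausdorff-Young inequality
$$\Big\| \sum_{\gamma \in \G} x_\gamma \gamma \Big\|_{L_X^{p'}(G)}
\le C \Big( \sum_{\gamma \in \G} \|x_\gamma\|^p \Big)^{1/p}$$
holds for all finitely supported families in $X$. For the circle $\T$
this is the \emph{Fourier type} $p$ of Peetre \cite{Pe}, and for the
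Cantor group $\D$ it is \emph{Walsh type} $p$. General groups were
first considered by Milman \cite{Mi}. The supremum $p(X,G)$ of the
admissible exponents is the sharp type of $X$ with respect to $G$.

How these notions depend on the group is a long-standing question,
and its basic case is the comparison of the trigonometric and Walsh
systems, see \cite{GKKT} and \cite{PW}. In this paper we settle that
case for the sharp exponents: every Banach space satisfies
$$p(X,\T) = p(X,\D).$$
The main point is the inequality $p(X,\T) \le p(X,\D)$.

By Kwapie\'n's theorem \cite{Kw}, both conditions characterize Hilbert
spaces up to isomorphism when $p=2$. Bourgain \cite{B1,B2} proved that
each of the two exponents exceeds $1$ exactly when $X$ is $B$-convex,
but his argument does not preserve their values. The groups $\T$, $\Z$
and $\R$ give the same notion \cite{Ko}, and so do a group and its dual
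\cite{HL}. Further comparisons are in \cite{An} and \cite{Pa}. The
result closest to ours is due to Hinrichs and Piotrowski \cite{HP}, who
showed that Fourier type $2$ of an operator passes from $\T$ to every
locally compact abelian group. For $p<2$, however, transference from
$\T^n$ to its subgroup of order $2^n$ and exponent $2$ loses a fixed
factor in each coordinate. This loss is a power of $2^n$, and so it
changes the exponent.

In section \ref{Section-Statement} we attach to each matrix $U$ a
number $\rho(U)$, the growth rate of its tensor powers acting on
$X$-valued functions. In section \ref{Section-Reductions} we see that
$p(X,\D)$ is determined by the value of $\rho$ at the Hadamard matrix
of order $2$. The easier inequality $p(X,\D) \le p(X,\T)$ is also
obtained there. The Cooley-Tukey factorization \cite{CT} builds the
Fourier matrix of order $2^L$ from $L$ layers of Walsh transforms,
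separated by unimodular twiddle factors. In section
\ref{Section-Growth} we state that such factors never change $\rho$,
and we deduce the main result.

Sections \ref{Section-Two} and \ref{Section-Many} contain the proof of
that statement. The argument has a parallel in the work of
Garc\'{\i}a-Cuerva, Marco and Parcet \cite{GMP} on compact semisimple
Lie groups. They assemble their test functions from disjointly
supported copies of one function. They then multiply by the Weyl
denominator, which transforms by a character under a finite linear
group, and this turns the Fourier transform of the group into that of
a torus. In section \ref{Section-Two} we construct a function $\kappa$
on a vector space over $\F_2$ which plays a similar role. It transforms
by a character under a finite group of linear maps, and the values of
that character are the twiddle factors. A twisted transform with two
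layers, applied to disjointly supported copies of functions built from
$\kappa$, then acts as an untwisted one. Moreover $\kappa$ is recovered
afterwards, so it costs only a constant however often it is used.
Producing phases from a reusable eigenvector is familiar in quantum
computation under the name of catalysis, see \cite{Am}.

In section \ref{Section-Many} we pass from two layers to any number of
them by induction. Our construction depends on the characteristic being
$2$, and we have to leave the following question unanswered.

\medskip

\noindent \textbf{Problem:} Let $\ell$ be an odd prime. Is it true that
$p(X,\T) \le p(X,\F_\ell^{\N})$ for every Banach space $X$?

\section{Formulation of the problem}
\label{Section-Statement}

From now on $X$ is a non-zero complex Banach space. We write
$\T = \R/\Z$, $\D = \F_2^{\N}$ and $e(t) = e^{2\pi i t}$. Compact
groups carry their Haar probability measure $\mu$. This is the result
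we want to prove.

\begin{theorem} \label{Main}
Let $1 \le r < p \le 2$.
\begin{itemize}
\item[$(a)$] If $X$ has Fourier type $p$, then it has Walsh type $r$.
\item[$(b)$] If $X$ has Walsh type $p$, then it has Fourier type $r$.
\end{itemize}
Consequently $p(X,\T) = p(X,\D)$.
\end{theorem}

We shall reformulate it in terms of finite matrices. A \emph{random
function} on a finite set $\Omega$ is a random variable with finitely
many values in $\C^\Omega$. We do not distinguish two random functions
which have the same distribution modulo unimodular scalars. Tensor
products are formed from independent copies.

\begin{definition}
Given a random function $z$ on $\Omega$, let $[z]$ be the least
constant such that
$$\Big( \E \Big\| \sum_{\omega \in \Omega} z(\omega) x_\omega \Big\|^2
\Big)^{1/2} \le [z] \, \Big( \frac{1}{|\Omega|} \sum_{\omega \in \Omega}
\|x_\omega\|^2 \Big)^{1/2}$$
for all $x_\omega \in X$. Fubini's theorem gives
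$[z \otimes z'] \le [z][z']$, so we may define
$$\rho(z) = \lim_{N \to \infty} [z^{\otimes N}]^{1/N} \le [z].$$
For a matrix $A = (A(k,j))$, the numbers $[A]$ and $\rho(A)$ are those
of a uniformly chosen row of $A$.
\end{definition}

These numbers do not change if the rows and columns of $A$ are permuted
or multiplied by unimodular scalars. A uniformly chosen point mass has
$\rho = 1$. The Walsh and Fourier matrices are
$$W_d(k,j) = (-1)^{k \cdot j} \quad (k,j \in \F_2^d), \qquad
F_M(k,j) = e(kj/M) \quad (0 \le k,j < M).$$
We put $\rho_X = \rho(W_1)$. Then $\sqrt{2} \le \rho_X \le 2$ and
$\rho(W_d) = \rho_X^d$.

The letters $\jj$ and $\kk$ will denote uniformly distributed column
and row indices, independent of everything else.

\begin{lemma} \label{Step}
Let $(z_j)$ be a family of jointly distributed random functions on
$\Omega$, indexed by the columns of a matrix $A$. Then
$$\rho \Big( \sum_j A(\kk,j) z_j \Big) \le \rho(A) \, \rho(z_{\jj}).$$
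\end{lemma}

\begin{proof}
Apply the definition of $[A]$ to the vectors
$\sum_\omega z_j(\omega) x_\omega$, square and take expectations. This
gives the inequality with $[\,\cdot\,]$ in place of $\rho$. Now use it
for $A^{\otimes N}$ and the tensor product of $N$ independent copies of
the family.
\end{proof}

\begin{definition}
Let $V_s = \F_2^{d_s}$ for $1 \le s \le L$. A matrix with rows and
columns indexed by $V_1 \times \cdots \times V_L$ is a \emph{layered
matrix} with $L$ layers if it has the form
$$U(k,j) = \prod_{s=1}^L (-1)^{k_s \cdot j_s} \,
\tau_s(k_s, j_{s+1}, \ldots, j_L),$$
where the $\tau_s$ are arbitrary functions whose values are roots of
unity. Its order is $2^d$, with $d = d_1 + \cdots + d_L$.
\end{definition}

A tensor product of such matrices again has $L$ layers. The example to
keep in mind is $F_{2^L}$. If $k = \sum_s k_s 2^{s-1}$ and
$j = \sum_s j_s 2^{L-s}$ with binary digits, then
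\begin{equation} \label{Digits}
e(kj/2^L) = \prod_{s=1}^L (-1)^{k_s j_s} \,
e \Big( k_s \sum_{t > s} j_t 2^{s-t-1} \Big).
\end{equation}
The next lemma is the fast Fourier transform.

\begin{lemma} \label{FFT}
Let $(z_j)_{j \in \F_2^d}$ be a family of random functions and let $U$
be a random layered matrix of order $2^d$, which may depend on the
family. Then
$$\rho \Big( \sum_j U(\kk,j) z_j \Big) \le \rho_X^d \, \rho(z_{\jj}).$$
In particular $\rho(U) \le \rho_X^d$ for every fixed layered matrix of
order $2^d$.
\end{lemma}

\begin{proof}
Split the layers into single bits and attach each $\tau_s$ to the last
bit of its layer. With subscripts now denoting bits, we get
$$U(k,j) = \prod_{s=1}^d (-1)^{k_s j_s} \,
\vartheta_s(k_1, \ldots, k_s, j_{s+1}, \ldots, j_d),
\qquad |\vartheta_s| = 1.$$
Put $z^{(0)}(j) = z_j$ and
$$z^{(s)}(k_1, \ldots, k_s, j_{s+1}, \ldots, j_d) = \vartheta_s
\sum_{j_s \in \F_2} (-1)^{k_s j_s}
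z^{(s-1)}(k_1, \ldots, k_{s-1}, j_s, \ldots, j_d).$$
Regard $z^{(s)}$ as a random function by choosing its indices
uniformly. Lemma \ref{Step} gives
$\rho(z^{(s)}) \le \rho_X \, \rho(z^{(s-1)})$, and
$z^{(d)}(k) = \sum_j U(k,j) z_j$. The last assertion is the case of
point masses.
\end{proof}

\section{Some reductions of the problem}
\label{Section-Reductions}

Here we relate the two notions of type to the numbers $\rho$. First we
record what each of them implies. Then we show that a bound on $\rho_X$
yields both, with an arbitrarily small loss in the exponent.

\subsection{Necessary conditions}

We need the sampling inequality used by Gallagher \cite{Ga} for the
large sieve.

\begin{lemma} \label{Sampling}
Let $h: \T \to X$ be a trigonometric polynomial and let
$I_v = [v/M, (v+1)/M)$. Then
$$\Big( \frac{1}{M} \sum_{v=0}^{M-1} \sup_{I_v} \|h\|^2 \Big)^{1/2}
\le \|h\|_{L_X^2(\T)} + \frac{1}{M} \|h'\|_{L_X^2(\T)}.$$
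\end{lemma}

\begin{proof}
We have $\sup_{I_v} \|h\| \le M \int_{I_v} \|h\| + \int_{I_v} \|h'\|$.
Apply the Cauchy-Schwarz inequality to both integrals and take the
quadratic mean over $v$.
\end{proof}

\begin{proposition} \label{Necessary}
If $X$ has Walsh type $p$, then $\rho_X \le 2^{1/p}$. If $X$ has
Fourier type $p$, then $\rho(F_M) \le C M^{1/p}$ with $C$ independent
of $M$.
\end{proposition}

\begin{proof}
Since $p \le 2 \le p'$, H\"older's inequality shows that Walsh type $p$
implies $[W_d] \le C 2^{d/p}$. This gives the first assertion. For the
second, apply lemma \ref{Sampling} to
$h(t) = \sum_{j=0}^{M-1} x_j e(jt)$. The coefficients of $h'/M$ have
norms at most $2\pi \|x_j\|$, so Fourier type $p$ gives
$[F_M] \le C M^{1/p}$.
\end{proof}

\subsection{Sufficient conditions}

As in Bourgain's work \cite{B2}, we begin with sums of a given number
of characters. The random choice in the proof is an instance of
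universal hashing \cite{CW}. It is used once for $X$ and once for
$X^*$.

\begin{proposition} \label{Sufficient}
Let $1 \le r < p \le 2$ and assume that $\rho_X \le 2^{1/p}$. Then $X$
has Walsh type $r$ and Fourier type $r$.
\end{proposition}

\begin{proof}
Fix $r < s < p$ and let $G$ be $\D$ or $\T$. Consider
$f = \sum_{\gamma \in A} x_\gamma \gamma$, where $A \subset \G$ is
finite and non-empty and $\|x_\gamma\| \le 1$. The constants below do
not depend on $f$ or $A$.

Let $Q = \{0, \ldots, M-1\}^d$ with $|Q| \ge |A|$, where $M \ge 2$,
$d \ge 1$, and $M=2$ if $G = \D$. For $\theta \in G^d$ define
$t_\gamma \in [0,1)^d$ by $\gamma(\theta_i) = e(t_{\gamma,i})$. Put
$v_\gamma = \lfloor M t_\gamma \rfloor \in Q$ and let $n_v$ be the
number of $\gamma \in A$ with $v_\gamma = v$. For a random $\theta$,
two distinct characters have the same $v_\gamma$ with probability
$2^{-d}$ if $G = \D$, and with probability at most $(2/M)^d$ if
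$G = \T$. So we may choose $\theta$ such that
\begin{equation} \label{Collisions}
\sum_{v \in Q} n_v^2 \le 2 |Q| \quad (G = \D), \qquad
\sum_{v \in Q} n_v^2 \le (1 + 2^d) |Q| \quad (G = \T).
\end{equation}
For $\beta \in G$ and $u \in Q$ we have
\begin{equation} \label{Restriction}
f(\beta + u \cdot \theta) = \sum_{\gamma \in A} \gamma(\beta) \,
x_\gamma \, e(u \cdot t_\gamma).
\end{equation}

\noindent $(i)$ \textbf{The quadratic mean of $f$.} We claim that
\begin{equation} \label{Few}
\|f\|_{L_X^2(G)} \le C |A|^{1/s}.
\end{equation}
By translation invariance it suffices to bound the quadratic mean of
\eqref{Restriction} over $u \in Q$, uniformly in $\beta$. Once $M$ is
fixed we take $d$ minimal, so that $|Q| \le M|A|$.

If $G = \D$, the right side of \eqref{Restriction} is
$\sum_v W_d(u,v) y_v$ with $\|y_v\| \le n_v$. Its quadratic mean is at
most $\sqrt{2} \, [W_d] \le C 2^{d/s}$. If $G = \T$, we expand
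$$e(u \cdot t_\gamma) = e(u \cdot v_\gamma / M) \sum_{\alpha}
\frac{(2\pi i)^{|\alpha|}}{\alpha!} \, (u/M)^\alpha \,
(M t_\gamma - v_\gamma)^\alpha,$$
where $\alpha$ runs over all multi-indices. Both powers have modulus at
most $1$. Treating each $\alpha$ as before, we obtain the bound
$$e^{2\pi d} (1+2^d)^{1/2} \, [F_M^{\otimes d}]
\le (2 e^{2\pi})^d \, [F_M^{\otimes d}].$$
Let $M$ be a power of $2$ with $2 e^{2\pi} M^{1/p} < M^{1/s}$. By
\eqref{Digits} and lemma \ref{FFT} we have $\rho(F_M) \le M^{1/p}$, so
the bound is at most $C M^{d/s}$. This proves \eqref{Few}. Since $W_d$
is symmetric, duality gives $\rho_{X^*} = \rho_X$. Hence \eqref{Few}
also holds in $X^*$.

\smallskip

\noindent $(ii)$ \textbf{The integral of $f$ over a set.} We claim that
every measurable $B \subset G$ satisfies
\begin{equation} \label{Restricted}
\int_B \|f\| \, d\mu \le C \big( |A| \, \mu(B) \big)^{1/s}.
\end{equation}
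For $\D$ we keep the same $Q$. For $\T$ we now take $d=1$ and
$M = \max(|A|,2)$. In both cases $|Q| \le 2|A|$, and
\eqref{Collisions} gives $\sum_v n_v^2 \le 3|Q|$.

Fix $\beta$ and let
$B_\beta = \{u \in Q: \beta + u \cdot \theta \in B\}$. For
$u \in B_\beta$ choose a unit functional $x_u^*$ which norms
$f(\beta + u \cdot \theta)$, and put
$h(t) = \sum_{u \in B_\beta} x_u^* \, e(u \cdot t)$. Let
$H_v = \|h(v/2)\|$ if $G = \D$, and $H_v = \sup_{I_v} \|h\|$ if
$G = \T$. By \eqref{Few} in $X^*$, combined with lemma \ref{Sampling}
when $G = \T$, we have $\sum_v H_v^2 \le C |Q| \, |B_\beta|^{2/s}$.
Therefore
$$\sum_{u \in B_\beta} \|f(\beta + u \cdot \theta)\| =
\sum_{\gamma \in A} \gamma(\beta) \langle x_\gamma, h(t_\gamma) \rangle
\le \sum_{v \in Q} n_v H_v \le C |Q| \, |B_\beta|^{1/s}.$$
The left side has integral $|Q| \int_B \|f\| \, d\mu$ in $\beta$, and
$|B_\beta|$ has integral $|Q| \mu(B)$. Jensen's inequality now gives
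\eqref{Restricted}.

\smallskip

Estimate \eqref{Restricted} says that
$(x_\gamma) \mapsto \sum_\gamma x_\gamma \gamma$ is of restricted weak
type $(s,s')$, that is, it maps $l_X^{s,1}(\G)$ into
$L_X^{s',\infty}(G)$. It also maps $l_X^1(\G)$ into $L_X^\infty(G)$.
By real interpolation \cite[chapter 5]{BL}, and since $r \le r'$, it
maps $l_X^r(\G)$ into $L_X^{r'}(G)$.
\end{proof}

Propositions \ref{Necessary} and \ref{Sufficient} already prove part
$(b)$ of theorem \ref{Main}. For part $(a)$ we have to bound $\rho_X$
in terms of $\rho(F_M)$.

\section{On the value of $\rho(U)$}
\label{Section-Growth}

The following result says that the upper bound given by the fast
Fourier transform is attained in every Banach space.

\begin{theorem} \label{Layers}
Every layered matrix $U$ of order $2^d$ satisfies
$\rho(U) = \rho_X^d$.
\end{theorem}

Part $(a)$ of theorem \ref{Main} follows from it. Indeed, if $X$ has
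Fourier type $p$, then \eqref{Digits} and proposition \ref{Necessary}
give $\rho_X^L = \rho(F_{2^L}) \le C 2^{L/p}$ for all $L$. Hence
$\rho_X \le 2^{1/p}$ and proposition \ref{Sufficient} applies. We also
obtain the formula
$$p(X,\T) = p(X,\D) = \frac{1}{\log_2 \rho_X}.$$

To prove theorem \ref{Layers} we shall build characters from point
masses by a long chain of linear combinations. Let $V$ be a finite
vector space over $\F_2$ and let $\mathrm{Aff}(V)$ be its group of
invertible affine maps. Two functions $z, z': V \to \C$ are
\emph{equivalent} if
$$z' = c \, \chi \cdot (z \circ g)$$
for some unimodular scalar $c$, some character $\chi$ of $V$ and some
$g \in \mathrm{Aff}(V)$. Choosing $\chi$ and $g$ uniformly produces a
random function which depends only on the class of $z$. We call it a
\emph{uniform element} of that class.

A function on a space of smaller dimension also determines a class on
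$V$: we transfer it by an injective affine map and extend it by zero.
The class does not depend on the map, and equivalent functions
determine the same class.

\begin{definition}
Let $\Class$ and $\Class'$ be classes of functions on $V$ and let $A$
be a matrix. A \emph{gate} from $\Class$ to $\Class'$ with matrix $A$
is a family of functions $z_j \in \Class$, the inputs, such that the
outputs $u_k = \sum_j A(k,j) z_j$ all belong to $\Class'$ and have one
and the same support, which contains the support of each input. The
gate is \emph{disjoint} if the inputs have pairwise disjoint supports.
\end{definition}

Replacing every $z_j$ by $\chi \cdot (z_j \circ g)$ gives another gate.
Let us do so with uniformly chosen $\chi$ and $g$. Lemma \ref{Step}
then shows that $\rho$ grows at most by the factor $\rho(A)$ when we
pass from a uniform element of $\Class$ to one of $\Class'$.

We say that a matrix with two layers is \emph{normalized} if it has the
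form
\begin{equation} \label{R}
R \big( (k,l),(i,j) \big) = (-1)^{k \cdot i + l \cdot j} \, \tau(k,j),
\qquad \tau(k,0) = \tau(0,j) = 1,
\end{equation}
where $k, i \in V_1$ and $l, j \in V_2$. Any matrix with two layers
takes this form after its rows and columns are multiplied by roots of
unity.

\begin{proposition} \label{Chain}
Let $R$ be a normalized matrix with two layers and order $2^d$. There
is a constant $C_R$ with the following property. For every $T \ge 1$
there are a space $V = \F_2^n$, classes $\Class_0, \ldots, \Class_N$ of
functions on $V$, and gates from $\Class_{t-1}$ to $\Class_t$ with
matrices $A_t$, such that
\begin{itemize}
\item[$(\mathrm{G}1)$] $\Class_0$ is the class of the point masses and
$\Class_N$ that of the characters.
\item[$(\mathrm{G}2)$] For $t$ in a set $\mathcal{S}$ of $T$ indices,
the gate is disjoint and $A_t = R$.
\item[$(\mathrm{G}3)$] The remaining gates satisfy
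$\prod_{t \notin \mathcal{S}} \rho(A_t) \le C_R \, \rho_X^{n - Td}$.
\end{itemize}
\end{proposition}

This proposition gives
$\rho_X^n \le C_R \, \rho_X^{n-Td} \rho(R)^T$. Letting $T \to \infty$,
we obtain theorem \ref{Layers} for two layers. We prove the proposition
in section \ref{Section-Two}, and in section \ref{Section-Many} we show
that the same chain handles any number of layers.

\section{An expression for the twisted transform \\ with two layers}
\label{Section-Two}

Let $R$ be given by \eqref{R}, with $V_1 = \F_2^{d_1}$,
$V_2 = \F_2^{d_2}$ and $d = d_1 + d_2$. We first factor the twiddle.
Let $\nu = (\sigma, \lambda)$ run over all pairs of linear forms
$\sigma: V_1 \to \F_2$ and $\lambda: V_2 \to \F_2$. In the next lemma
their values are read as the integers $0$ and $1$.

\begin{lemma} \label{Factor}
There are roots of unity $\omega_\nu$ such that
$\tau(k,j) = \prod_\nu \omega_\nu^{\sigma(k) \lambda(j)}$.
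\end{lemma}

\begin{proof}
Write $\tau = e(\vartheta)$, where $\vartheta$ takes rational values
and vanishes if $k=0$ or $j=0$. Its Walsh coefficients $c_\nu$ are
rational. Since $\vartheta(k,j)$ equals
$\vartheta(k,j) - \vartheta(k,0) - \vartheta(0,j) + \vartheta(0,0)$,
we have
$$\vartheta(k,j) = \sum_\nu c_\nu \big( (-1)^{\sigma(k)} - 1 \big)
\big( (-1)^{\lambda(j)} - 1 \big)
= \sum_\nu 4 c_\nu \, \sigma(k) \lambda(j).$$
Take $\omega_\nu = e(4 c_\nu)$.
\end{proof}

Choose $m \ge 2$ with $\omega_\nu^m = 1$ for all $\nu$. Let
$P = \bigoplus_\nu \F_2^{m}$, with its standard dot product and its
standard basis $\varepsilon_{\nu,i}$, where $i \in \Z/m\Z$. Put
$q = \dim P$. We shall use the following linear maps of $P$.
\begin{itemize}
\item $S$ is the shift
$\varepsilon_{\nu,i} \mapsto \varepsilon_{\nu,i+1}$, and $D = S + 1$.
The transpose of $D$ is denoted by $D^{\top}$.
\item For $k \in V_1$, the map $\MM_k$ multiplies the block
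$\nu = (\sigma,\lambda)$ by $\sigma(k)$.
\item For $j \in V_2$, the map $\LL_j$ multiplies the block
$\nu = (\sigma,\lambda)$ by $\lambda(j)$.
\end{itemize}
The maps $\MM_k$ and $\LL_j$ are symmetric projections which depend
linearly on $k$ and $j$. They commute with each other, with $D$ and
with $D^{\top}$. If $\Pi$ is the projection onto a set of blocks, then
$1 + \Pi D$ shifts those blocks and fixes the others. In particular it
is invertible.

Define $\varphi: P \to \C$ by
$$\varphi \Big( \sum_\nu \varepsilon_{\nu, i_\nu} \Big) =
\prod_\nu \omega_\nu^{i_\nu}$$
on the vectors with exactly one non-zero coordinate in each block, and
by $\varphi = 0$ elsewhere. Lemma \ref{Factor} gives the transformation
rule
\begin{equation} \label{Eigen}
\varphi(a + \MM_k \LL_j D a) = \tau(k,j) \, \varphi(a)
\qquad \mbox{for all } a \in P.
\end{equation}
Let $\Theta: P \times P \to V_1$ be the bilinear map determined by
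$k \cdot \Theta(a,w) = \MM_k a \cdot w$. With variables
$a,b,y,w \in P$, $x_1 \in V_1$ and $x_2 \in V_2$, we introduce
\begin{align*}
\kappa(a,y) & = \varphi(a) \, (-1)^{a \cdot y}, \\
\kappa_1(x_1,a,y,w) & = \kappa(a,y) \, \one[x_1 = \Theta(a,w)], \\
\kappa_2(x_2,a,b,y) & = \kappa(a,y) \, \one[b = \LL_{x_2} a].
\end{align*}
We write $z \langle t \rangle$ for the tensor product of a function $z$
with the constant function $1$ on $\F_2^t$. This operation takes gates
to gates. In what follows a function also stands for its class.

\begin{lemma} \label{Cycle}
There are disjoint gates
\begin{itemize}
\item[$(i)$] from $\kappa$ to $\kappa_1$, with matrix $W_q$;
\item[$(ii)$] from $\kappa_1$ to $\kappa_2 \langle d_1 + q \rangle$,
with matrix $R$;
\item[$(iii)$] from $\kappa_2$ to $\kappa \langle d_2 + q \rangle$,
with matrix $W_q$.
\end{itemize}
They are defined on spaces of dimensions $d_1 + 3q$, $d + 4q$ and
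$d_2 + 3q$ respectively.
\end{lemma}

\begin{proof}
In each case the inputs will have disjoint supports and the matrix has
unimodular entries. So the condition on the supports of the outputs is
automatic, and we only have to identify the classes.

$(i)$ For $c \in P$ let $z_c = \kappa_1 \, \one[w = c]$. This is
$\kappa$ transferred by the injective affine map
$(a,y) \mapsto (\Theta(a,c), a, y, c)$. The outputs are
$(-1)^{\eta \cdot w} \kappa_1$ with $\eta \in P$, and they are
equivalent to $\kappa_1$.

$(ii)$ On $V_1 \times V_2 \times P^4$, with coordinates
$(x_1,x_2,a,b,y,w)$, put
$$w' = w + \LL_{x_2} D^{\top} (y + w).$$
For $(i,j) \in V_1 \times V_2$ we take the input
$$z_{i,j} = \kappa(a,y) \, \one \big[ x_2 = j, \ b = \LL_j a, \
x_1 + i = \Theta(a,w') \big].$$
These functions have disjoint supports. Since $1 + \LL_j D^{\top}$ is
invertible, $(x_1 + i, a, y, w')$ is a system of affine coordinates on
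the affine subspace $\{x_2 = j, \ b = \LL_j a\}$. In these coordinates
$z_{i,j}$ is exactly $\kappa_1$. By \eqref{R} and the definition of
$\Theta$, the outputs are
$$u_{k,l} = (-1)^{k \cdot x_1 + l \cdot x_2} \, \tau(k,x_2) \,
(-1)^{\MM_k a \cdot w'} \, \kappa(a,y) \, \one[b = \LL_{x_2} a].$$
Fix $k$ and make the invertible linear change of variables
$$a' = a + \MM_k D b, \qquad b' = b + \MM_k D b, \qquad
y' = y + \MM_k w,$$
leaving $x_1$, $x_2$ and $w$ untouched.

The conditions $b = \LL_{x_2} a$ and $b' = \LL_{x_2} a'$ are
equivalent. Indeed, on a block with $\lambda(x_2) = 1$ this follows
from $a' + b' = a + b$. On a block with $\lambda(x_2) = 0$ it follows
from the invertibility of $1 + \MM_k D$. When these conditions hold we
have $a' = a + \MM_k \LL_{x_2} D a$. Then \eqref{Eigen} gives
$\varphi(a') = \tau(k,x_2) \varphi(a)$, while $\MM_k^2 = \MM_k$ gives
$$a' \cdot y' = a \cdot y + \MM_k a \cdot w +
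\MM_k \LL_{x_2} D a \cdot (y + w) = a \cdot y + \MM_k a \cdot w'.$$
We arrive at the expression
\begin{equation} \label{Untwist}
u_{k,l} = (-1)^{k \cdot x_1 + l \cdot x_2} \, \kappa_2(x_2,a',b',y'),
\end{equation}
from which the twiddle has disappeared. Apart from the character, the
right side does not involve $x_1$ or $w$ in the new coordinates. So
$u_{k,l}$ is equivalent to $\kappa_2 \langle d_1 + q \rangle$.

$(iii)$ For $c \in P$ let
$z_c = \kappa(a,y) \, \one[b + \LL_{x_2} a = c]$, which is a translate
of $\kappa_2$. The output with index $\eta \in P$ is
$$(-1)^{\eta \cdot (b + \LL_{x_2} a)} \, \kappa(a,y) =
(-1)^{\eta \cdot b} \, \kappa(a, y + \LL_{x_2} \eta).$$
As $x_2 \mapsto \LL_{x_2} \eta$ is linear, this function is equivalent
to $\kappa \langle d_2 + q \rangle$.
\end{proof}

We can now prove proposition \ref{Chain}. Put $\Delta = d + 2q$ and
$n = 2q + T \Delta$. After tensoring with constant functions, the three
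gates of lemma \ref{Cycle} lead from $\kappa \langle t \Delta \rangle$
to $\kappa \langle (t+1) \Delta \rangle$, within dimension
$2q + (t+1)\Delta$. Using them for $t = 0, \ldots, T-1$, we go from
$\kappa$ to $\kappa \langle T \Delta \rangle$ inside $V = \F_2^n$. This
takes $T$ disjoint gates with matrix $R$ and $2T$ gates with matrix
$W_q$.

It remains to add one gate at each end. A matrix $A$ with one row and
$K$ entries of modulus $c$ satisfies $\rho(A) \le [A] \le Kc$. The
function $\kappa$ is a unimodular combination of at most $4^q$ point
masses, which gives a first gate with $\rho(A_1) \le 4^q$. For the last
gate let $a_0 = \sum_\nu \varepsilon_{\nu,0}$, so that
$\varphi(a_0) = 1$. Summing first over $\eta$, we see that
$$1 = 2^{-q} \sum_{c, \eta \in P}
(-1)^{a_0 \cdot y + \eta \cdot (a + c + a_0)} \, \kappa(a + c, y).$$
Each term of the sum is equivalent to $\kappa$. This gives a gate from
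$\kappa \langle T \Delta \rangle$ to the constant function on $V$, with
$\rho(A_N) \le 2^q$. Finally $2qT \le n - Td$ and $\rho_X \ge 1$, so
$(\mathrm{G}3)$ holds with $C_R = 8^q$. This proves proposition
\ref{Chain}.

\section{Twisted transforms with any number of layers}
\label{Section-Many}

We prove theorem \ref{Layers} by induction on the number of layers. It
is essential that the induction hypothesis covers layers of every
dimension and arbitrary twiddles. A matrix with one layer is a Walsh
matrix up to row factors, so that case is clear. Assume the result for
$L \ge 1$ layers and let $U$ have $L+1$ layers.

Put $Z = V_1 \times \cdots \times V_{L-1}$ and
$Y = V_L \times V_{L+1}$, with $|Z| = 2^h$ and $|Y| = 2^d$. If $L=1$,
then $Z$ is a single point. Separating the last two layers, we write
$$U \big( (k',k),(j',j) \big) = U_j(k',j') \, R(k,j)
\qquad (k', j' \in Z, \ \ k, j \in Y).$$
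Here $U_j$ is the product of the factors with $s \le L-1$, and for each
fixed $j$ it is a layered matrix on $Z$. After multiplying the rows and
columns of $U$ by roots of unity, we may assume that $R$ is normalized.
By lemma \ref{FFT} we only need to show that
$\rho(U) \ge \rho_X^{h+d}$.

Fix $T$ and take the chain of proposition \ref{Chain} for $R$. The plan
is to attach one copy of $Z$ to every possible position of a gate with
matrix $R$, and to postpone the transform in that copy for as long as
possible. If the gate does occur in that position, the two operations
together form a gate with matrix $U$.

\smallskip

\noindent $(i)$ \textbf{A large matrix with $L$ layers.} For
$t \in \mathcal{S}$ choose a map $J_t: V \to Y$ which equals $j$ on the
support of the $j$-th input of the $t$-th gate. This is possible
because the gate is disjoint. Let
$I = \mathcal{S} \times \mathrm{Aff}(V)$, and for $i = (t,g) \in I$ put
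$J_i = J_t \circ g$. On $Z^I \times V$ consider the matrix
$$\widetilde{U} \big( (b,\xi),(x,v) \big) = (-1)^{\xi \cdot v}
\prod_{i \in I} U_{J_i(v)}(b_i, x_i).$$
It is a layered matrix with the $L$ layers
$V_1^I, \ldots, V_{L-1}^I, V$. Indeed, for $s \le L-1$ its $s$-th
twiddle is
$$\prod_{i \in I} \tau_s \big( b_{i,s}, x_{i,s+1}, \ldots, x_{i,L-1},
J_i(v) \big),$$
which has the permitted form. The induction hypothesis gives
\begin{equation} \label{Lower}
\rho(\widetilde{U}) = \rho_X^{h|I| + n}.
\end{equation}

\smallskip

\noindent $(ii)$ \textbf{The intermediate random functions.} Given
$z: V \to \C$, a set $E \subset I$ and $b \in Z^I$, define a function
on $Z^I \times V$ by
$$z^{E,b}(x,v) = z(v) \prod_{i \in E} \one[x_i = b_i]
\prod_{i \notin E} U_{J_i(v)}(b_i, x_i).$$
Thus $E$ is the set of coordinates which have not yet been transformed.
For $F \subset I$ and $c \in Z^F$, let $b|c$ denote $b$ with its
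coordinates in $F$ replaced by $c$. Suppose that $F$ is disjoint from
$E$, and that each $J_i$ with $i \in F$ takes a constant value $y_i$ on
$\supp z$. Then the definition gives
\begin{equation} \label{Transform}
z^{E,b} = \sum_{c \in Z^F} \Big( \prod_{i \in F} U_{y_i}(b_i,c_i) \Big)
\, z^{E \cup F, \, b|c}.
\end{equation}

For $z \in \Class_t$ let
$$I_t(z) = \big\{ (t',g) \in I: \ t' > t \ \mbox{ and } \
J_{t'} \circ g \ \mbox{ is constant on } \supp z \big\}.$$
The cardinality $n_t$ of this set is the same for all
$z \in \Class_t$. This is because $(t',g) \mapsto (t', g \circ g_0)$ is
a bijection from $I_t(z)$ onto $I_t(z \circ g_0)$. We have $n_0 = |I|$
and $n_N = 0$.

Let $\zeta_t$ be the random function $z^{I_t(z),b}$, where $z$ is a
uniform element of $\Class_t$ and $b \in Z^I$ is uniform and
independent of $z$. By $(\mathrm{G}1)$, $\zeta_0$ is a uniform point
mass on $Z^I \times V$ and $\zeta_N$ is a uniform row of
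$\widetilde{U}$. Hence
\begin{equation} \label{Ends}
\rho(\zeta_0) = 1 \qquad \mbox{and} \qquad
\rho(\zeta_N) = \rho(\widetilde{U}).
\end{equation}

\smallskip

\noindent $(iii)$ \textbf{The passage from $\zeta_{t-1}$ to
$\zeta_t$.} Choose $\chi$, $g$ and $b$ uniformly and independently.
Transform the $t$-th gate by $z \mapsto \chi \cdot (z \circ g)$, and
call the resulting inputs and outputs $z_j$ and $u_k$. The outputs have
a common support, so $E = I_t(u_k)$ does not depend on $k$. Moreover
$u_{\kk}^{E,b}$ is distributed as $\zeta_t$. Put
$$E' = E \quad \mbox{if } t \notin \mathcal{S}, \qquad \qquad
E' = E \cup \{(t,g)\} \quad \mbox{if } t \in \mathcal{S}.$$
Then $E' \subset I_{t-1}(z_j)$ for every $j$. For the elements of $E$
this holds because $\supp z_j \subset \supp u_k$. For $(t,g)$ it holds
because $J_t \circ g = j$ on $\supp z_j$. The set
$F_j = I_{t-1}(z_j) \setminus E'$ therefore has the non-random
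cardinality
$$f_t = n_{t-1} - n_t - \one[t \in \mathcal{S}].$$

Apply \eqref{Transform} to $z_{\jj}$ with the sets $E'$ and $F_{\jj}$.
The coefficients form a random layered matrix of order $2^{h f_t}$,
whose row index is the restriction of $b$ to $F_{\jj}$. The functions
on the right side do not depend on that restriction, and for a uniform
$c$ they are distributed as $\zeta_{t-1}$. So lemma \ref{FFT} yields
\begin{equation} \label{Half}
\rho \big( z_{\jj}^{E',b} \big) \le \rho_X^{h f_t} \,
\rho(\zeta_{t-1}).
\end{equation}

If $t \notin \mathcal{S}$, linearity gives
$u_k^{E,b} = \sum_j A_t(k,j) z_j^{E',b}$. By lemma \ref{Step} and
\eqref{Half},
\begin{equation} \label{Plain}
\rho(\zeta_t) \le \rho(A_t) \, \rho_X^{h f_t} \, \rho(\zeta_{t-1}).
\end{equation}
If $t \in \mathcal{S}$, put $i = (t,g)$ and apply \eqref{Transform} to
each $z_j$ with $F = \{i\}$ and $y_i = j$. We get
$$u_k^{E,b} = \sum_{j \in Y} \sum_{c \in Z} R(k,j) \, U_j(b_i,c) \,
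z_j^{E', \, b|c} = \sum_{(c,j)} U \big( (b_i,k),(c,j) \big) \,
z_j^{E', \, b|c}.$$
The family on the right does not depend on the row index $(b_i,k)$. For
a uniform column index $(c,j)$ it is distributed as $z_{\jj}^{E',b}$.
Thus lemma \ref{Step} and \eqref{Half} give
\begin{equation} \label{Special}
\rho(\zeta_t) \le \rho(U) \, \rho_X^{h f_t} \, \rho(\zeta_{t-1}).
\end{equation}

\smallskip

We multiply \eqref{Plain} and \eqref{Special} over all $t$. Since
$\sum_t f_t = |I| - T$, relations \eqref{Lower}, \eqref{Ends} and
$(\mathrm{G}3)$ give
$$\rho_X^{h|I| + n} = \rho(\widetilde{U}) \le
C_R \, \rho_X^{n - Td} \, \rho_X^{h(|I| - T)} \, \rho(U)^T.$$
In other words $\rho_X^{h+d} \le C_R^{1/T} \rho(U)$. The constant $C_R$
does not depend on $T$, so $\rho(U) \ge \rho_X^{h+d}$. This closes the
induction and proves theorems \ref{Layers} and \ref{Main}.

\begin{remark}
Theorem \ref{Main} identifies the two sharp exponents, but it makes no
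assertion about the endpoint $r = p$. Under Fourier type $p$ the proof
gives $[W_n] \le 2^{n/p + o(n)}$. We have not tried to estimate the
error term, since the matrix $\widetilde{U}$ is much larger than $U$ at
each stage of the induction.
\end{remark}

\begin{remark}
The Walsh type $r$ constant in part $(a)$ is bounded in terms of $p$,
$r$ and the Fourier type $p$ constant alone. Otherwise there would be a
sequence of spaces with bounded Fourier type $p$ constants and
unbounded Walsh type $r$ constants. By Minkowski's inequality their
$l^p$-sum would have Fourier type $p$, contradicting theorem
\ref{Main}. The same applies to part $(b)$.
\end{remark}

\begin{remark}
The argument of this section would work over any prime field, given an
analog of proposition \ref{Chain}. The characteristic enters through
identity \eqref{Untwist}. There we need the maps $\MM_k$ and $\LL_j$ to
be projections and, at the same time, to depend linearly on $k$ and
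$j$. This is possible because every element of $\F_2$ is idempotent. We
have no substitute for that identity in odd characteristic, which is
why the problem stated in the introduction remains open.
\end{remark}

\bibliographystyle{amsplain}

\begin{thebibliography}{99}
\bibitem{Am} M. Amy, M. Crawford, A.N. Glaudell, M.L. Macasieb,
S.S. Mendelson and N.J. Ross, \emph{Catalytic embeddings of quantum
circuits}, arXiv:2305.07720.
\bibitem{An} M.E. Andersson, \emph{On the vector valued
Hausdorff-Young inequality}, Ark. Mat. \textbf{36} (1998), 1--30.
\bibitem{BL} J. Bergh and J. L\"ofstr\"om, \emph{Interpolation Spaces.
An Introduction}, Springer-Verlag (1976).
\bibitem{B1} J. Bourgain, \emph{A Hausdorff-Young inequality for
$B$-convex Banach spaces}, Pacific J. Math. \textbf{101} (1982),
255--262.
\bibitem{B2} J. Bourgain, \emph{Vector-valued Hausdorff-Young
inequalities and applications}, Lecture Notes in Math. \textbf{1317},
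Springer-Verlag (1988), 239--249.
\bibitem{CW} J.L. Carter and M.N. Wegman, \emph{Universal classes of
hash functions}, J. Comput. System Sci. \textbf{18} (1979), 143--154.
\bibitem{CT} J.W. Cooley and J.W. Tukey, \emph{An algorithm for the
machine calculation of complex Fourier series}, Math. Comp.
\textbf{19} (1965), 297--301.
\bibitem{Ga} P.X. Gallagher, \emph{The large sieve}, Mathematika
\textbf{14} (1967), 14--20.
\bibitem{GKKT} J. Garc\'{\i}a-Cuerva, K.S. Kazarian, V.I. Kolyada and
J.L. Torrea, \emph{Vector-valued Hausdorff-Young inequality and
applications}, Russian Math. Surveys \textbf{53} (1998), 435--513.
\bibitem{GMP} J. Garc\'{\i}a-Cuerva, J.M. Marco and J. Parcet,
\emph{Sharp Fourier type and cotype with respect to compact semisimple
Lie groups}, arXiv:math/0312244.
\bibitem{HL} A. Hinrichs and H.H. Lee, \emph{Duality of Fourier type
with respect to locally compact abelian groups}, KAIST Research Report
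03-9.
\bibitem{HP} A. Hinrichs and M. Piotrowski, \emph{Fourier type $2$
operators with respect to locally compact abelian groups}, Math. Nachr.
\textbf{276} (2004), 57--62.
\bibitem{Ko} H. K\"onig, \emph{On the Fourier-coefficients of
vector-valued functions}, Math. Nachr. \textbf{152} (1991), 215--227.
\bibitem{Kw} S. Kwapie\'n, \emph{Isomorphic characterizations of inner
product spaces by orthogonal series with vector valued coefficients},
Studia Math. \textbf{44} (1972), 583--595.
\bibitem{Mi} M. Milman, \emph{Complex interpolation and geometry of
Banach spaces}, Ann. Mat. Pura Appl. \textbf{136} (1984), 317--328.
\bibitem{Pa} I.S. Park, \emph{On the vector valued Fourier transform
and compatibility of operators}, arXiv:math/0208253.
\bibitem{Pe} J. Peetre, \emph{Sur la transformation de Fourier des
fonctions \`a valeurs vectorielles}, Rend. Sem. Mat. Univ. Padova
\textbf{42} (1969), 15--26.
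\bibitem{PW} A. Pietsch and J. Wenzel, \emph{Orthonormal Systems and
Banach Space Geometry}, Encyclopedia Math. Appl. \textbf{70}, Cambridge
Univ. Press (1998).
\end{thebibliography}

\end{document}
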